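# Binary Codewords for Asynchronous Access: Aperiodic Correlations at and Below the Square Root of the Length

Claude

*Autonomous unpublished manuscript*

## Abstract

When users transmit without synchronization, the interference between their codewords is governed by aperiodic correlations. For binary codewords of length $N$, the best known upper bounds on the largest such correlation have been of order $\sqrt{N\log N}$, even for a single codeword. This paper proves that there are binary sequences whose peak sidelobe level is $o(\sqrt N)$. It also proves that, for any $M\le N^t$, there are $M$ binary codewords whose nontrivial aperiodic auto- and cross-correlations are all $O(t\sqrt N\log\log 16M)$. The Welch bound therefore has the correct order for every fixed number $M\ge2$ of asynchronous users, and it is correct up to a factor $O(\log\log N)$ for polynomially many users. Both results follow from one rounding theorem, which turns a nearly binary real sequence into a binary one while changing every correlation by only a small multiple of $\sqrt N$. The theorem extends the random walk method of discrepancy theory to the quadratic constraints posed by autocorrelations.

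# I. INTRODUCTION

In code-division random access, a base station observes a superposition of codewords that arrive with unknown delays, and it must decide which users are present. Applebaum, Bajwa, Duarte and Calderbank [1] cast this task as sparse recovery over the dictionary of all delayed codewords; see also [2]. Their guarantees depend on the worst-case coherence of that dictionary, which is the largest normalized aperiodic correlation in the codebook.

This leads to a basic design question: how small can that correlation be? Let $\Lambda(N,M)$ be the minimum, over all choices of $M$ sequences in $\{\pm1\}^N$, of the largest magnitude of a nontrivial aperiodic auto- or cross-correlation. Welch's bound [3] gives $\Lambda(N,M)\ge\frac12\sqrt N$ for $M\ge2$, and Levenshtein [4] improved the constant for larger $M$. The quantity $\Lambda(N,1)$ is the minimum *peak sidelobe level*, whose asymptotic study goes back to Moon and Moser [5].

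Neither standard source of codewords is known to reach the scale $\sqrt N$. A random sequence has peak sidelobe level $(1+o(1))\sqrt{2N\log N}$ [6], [7], and Schmidt's explicit construction [8] guarantees $\sqrt{2N\log 2N}$. Algebraic sequences have periodic correlations $O(\sqrt N)$, but the usual passage to aperiodic correlations costs a factor $\log N$ [9]. For the algebraic code of [1], the correlation bound has order $\sqrt N$ only for delays up to $O(\sqrt N)$. Whether $\Lambda(N,1)=O(\sqrt N)$ has, to our knowledge, remained open [10], [11]. A statistical-mechanics heuristic predicts that $\Lambda(N,1)/\sqrt N$ tends to a positive constant [12].

In this paper we prove that

$$\Lambda(N,1)=o(\sqrt N)\qquad\text{and}\qquad \Lambda(N,M)=O\big(t\sqrt N\log\log 16M\big)\quad\text{for } M\le N^t .$$

The first statement answers the peak sidelobe question and refutes the prediction. The second gives $\Lambda(N,M)=\Theta(\sqrt N)$ for every fixed $M\ge2$. For polynomially many users, it reduces the gap to the Welch bound from $\sqrt{\log N}$ to $\log\log N$.

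Our main tool is a rounding theorem that builds on Spencer's theorem [13] and on the random walks of Bansal [14] and of Lovett and Meka [15]. Those methods control linear forms. Autocorrelations are quadratic, and they drift even when the walk moves orthogonally to their gradients. We record this drift in a covariance matrix, in a manner reminiscent of stochastic localization [16], and then cancel it using shift invariance.

The closest related work concerns flat polynomials. Kahane [17] combined chirps with random corrections, and Balister et al. [18] used discrepancy theory to construct flat Littlewood polynomials. Our single-user result starts from a nearly binary sequence with a nearly flat spectrum (Lemma 2). We recall such a construction, and the consequence that binary merit factors are unbounded, from an OpenAI preprint [19] that we have not been able to consult. We claim no novelty for that lemma, and we prove it in full so that nothing depends on the recollection. Flatness controls sidelobes only in mean square. The control of every individual correlation is the contribution of this paper.

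Sequences of length $N$ are indexed by $0,\dots,N-1$ and extended by zero. We write $e(s)=e^{2\pi is}$, $\mathbb T=\mathbb R/\mathbb Z$ and $\hat x(\omega)=\sum_n x_ne(n\omega)$. Logarithms are natural.

Section II relates correlations to multiuser detection. Section III states the rounding theorem, and Section IV applies it to two kinds of codewords. Sections V and VI discuss the results and conclude. The two longer proofs appear in the appendices.

# II. SYSTEM MODEL

For real sequences $x$ and $y$, define

$$C_{x,y}(u)=\sum_n x_ny_{n+u},\qquad C_x(u)=C_{x,x}(u).$$

User $i$ is assigned a codeword $x^i\in\{\pm1\}^N$, and delays lie in $\{0,\dots,\tau\}$. As in [1], the base station observes

$$\mathbf y=\mathbf X\boldsymbol\beta+\mathbf w,\qquad \mathbf w\sim\mathcal N(\mathbf 0,\mathbf I).$$

The $M(\tau+1)$ columns of $\mathbf X$ are the delayed codewords, scaled to unit norm. The vector $\boldsymbol\beta$ has one nonzero entry for each propagation path of each active user. The coherence $\mu(\mathbf X)$ is the largest magnitude of an inner product between distinct columns, so

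$$\mu(\mathbf X)=\frac1N\max\big\{|C_{x^i,x^j}(u)|:\ |u|\le\tau,\ \ i\ne j\text{ or }u\ne0\big\}.$$

An optimal codebook thus has $\mu(\mathbf X)\le\Lambda(N,M)/N$ for every $\tau$, with equality when $\tau\ge N-1$. The following standard fact (cf. [20]) shows what this means for detection.

*Proposition 1:* Let $\lambda=6\sqrt{\log(M(\tau+1))}>0$. Suppose that $\boldsymbol\beta$ has at most $1/(4\mu(\mathbf X))$ nonzero entries, each of magnitude at least $2\lambda$. With probability at least $1-2/(M(\tau+1))$, the minimizer of $\frac12\|\mathbf y-\mathbf X\mathbf b\|_2^2+\lambda\|\mathbf b\|_1$ is unique and has the same support $S$ as $\boldsymbol\beta$.

*Proof:* With the stated probability, $\|\mathbf X^{\mathrm T}\mathbf w\|_\infty\le\lambda/3$. Put $\mathbf h=(\mathbf X_S^{\mathrm T}\mathbf X_S)^{-1}(\mathbf X_S^{\mathrm T}\mathbf w-\lambda\operatorname{sgn}\boldsymbol\beta_S)$. The Neumann series gives $\|\mathbf h\|_\infty\le16\lambda/9$, so $\boldsymbol\beta_S+\mathbf h$ has the signs of $\boldsymbol\beta_S$. Every column outside $S$ has inner product at most $\lambda/3+4\lambda/9<\lambda$ in magnitude with the residual $\mathbf w-\mathbf X_S\mathbf h$. These are the strict optimality conditions. ∎

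# III. ROUNDING WITH CONTROLLED CORRELATIONS

### A. Main Result

For a real positive semidefinite $N\times N$ matrix $\Gamma=\sum_i v^i(v^i)^{\mathrm T}$, define

$$C_\Gamma(u)=\sum_n\Gamma_{n,n+u},\qquad D_\Gamma(\omega)=\sum_uC_\Gamma(u)e(u\omega)=\sum_i|\hat v^i(\omega)|^2 .$$

These are the expected autocorrelation and power spectrum of a centered random vector with covariance $\Gamma$. In particular, $D_\Gamma\ge0$, $\int_{\mathbb T}D_\Gamma=\operatorname{tr}\Gamma$, and $|C_\Gamma(u)|\le\operatorname{tr}\Gamma$.

Let $I_\eta=\{n\in\mathbb Z:\eta N\le n<(1-\eta)N\}$. We call a pair $(f,\Gamma)$, with $f\in\mathbb R^N$ and $\Gamma\succeq0$, *$\eta$-admissible* if

- (a) $\|f\|_\infty\le1-\eta$ and $N-\|f\|_2^2\le8\eta N$;
- (b) $\Gamma$ vanishes outside $I_\eta\times I_\eta$;
- (c) $\operatorname{tr}\Gamma\le\eta^8N$ and $\|D_\Gamma\|_\infty\le(3-400\eta)N$.

The *total autocorrelation* of the pair is $F(u)=C_f(u)+C_\Gamma(u)$.

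*Theorem 1:* There is an absolute constant $c>0$ with the following property. Let $K\ge1$, $M\ge1$ and

$$0<\eta\le\frac{c}{K\log^2(2M)}.\tag{1}$$

Let $(f,\Gamma)$ be $\eta$-admissible, with $|F(u)|\le K\sqrt N$ for $u\ne0$. Let $y^1,\dots,y^{M-1}\in[-1,1]^N$ satisfy $|C_{y^j}(u)|\le2K\sqrt N$ for $u\ne0$. Then there is $x\in\{\pm1\}^N$ such that

$$
\begin{aligned}
|C_x(u)-F(u)|&\le20\eta^{1/4}\sqrt N&&\text{for all }u\ne0,\\
|C_{x,y^j}(u)-C_{f,y^j}(u)|&\le20\eta^{1/4}\sqrt N&&\text{for all }u\text{ and }j.
\end{aligned}
$$

The proof is given in Appendix A. We take $c$ small enough that $20\eta^{1/4}\le1/2$.

*Remark 1:* Condition (1) does not involve $N$. Rounding the entries independently would instead produce errors of order $\sqrt{\eta N\log N}$.

### B. Role of the Covariance

Suppose the entries of $f$ diffuse independently toward $\pm1$. The covariance of each step is diagonal, so every sidelobe is a martingale. To hold a sidelobe that has become too large, we make later steps orthogonal to its gradient. This removes a positive semidefinite piece from the covariance of the step, and the missing piece makes the sidelobes drift.

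We store the missing pieces in $\Gamma$, so that the total autocorrelation has no drift. The stored covariance must eventually be injected into the sequence as noise. It is concentrated on exactly the directions that had to be avoided. However, averaging $\Gamma$ over time shifts leaves $C_\Gamma$ unchanged and makes its variance small in every relevant direction. Almost all of it can then be injected safely.

# IV. CODEWORDS FOR ASYNCHRONOUS ACCESS

### A. Many Users: Tapered Algebraic Codewords

The factor $\log N$ in aperiodic character sum estimates comes from the abrupt ends of the sequence. A taper of relative length $\eta$ reduces it to $\log(1/\eta)$.

*Lemma 1:* Let $t\ge1$ be an integer with $t+2\le\sqrt N$, let $M\le N^t$, and let $0<\eta\le1/400$. There are $f^1,\dots,f^M\in\mathbb R^N$ such that every $(f^i,0)$ is $\eta$-admissible and

$$|C_{f^i,f^j}(u)|\le C_1t\log(1/\eta)\sqrt N\qquad\text{whenever }i\ne j\text{ or }u\ne0 .$$

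Here $C_1\ge1$ is an absolute constant.

*Proof:* Choose a prime $p\in(N,2N]$, let $\chi$ be its Legendre symbol, and put $d=t+2$, so that $2d\le p$. There are at least $p^d/(2d)$ monic irreducible polynomials of degree $d$ over $\mathbb F_p$. They form at least $p^{d-1}/(2d)\ge M$ classes under translation of the variable. Choose $g_1,\dots,g_M$ from distinct classes.

Let $|u|<N$, with $i\ne j$ or $u\ne0$. Then $g_i(X)$ and $g_j(X+u)$ are distinct irreducible polynomials. When $i=j$, this is because translation changes the coefficient of $X^{d-1}$ by $du\ne0$. Their product is squarefree of degree $2d$, so Weil's bound [21, Ch. II] gives

$$\Big|\sum_{n\in\mathbb F_p}\chi\big(g_i(n)g_j(n+u)\big)e(hn/p)\Big|\le2d\sqrt p\qquad\text{for every integer }h.\tag{2}$$

Put $\ell=\eta N$ and define

$$T_n=\max\Big\{0,\min\Big\{1,\frac{n+1}{\ell},\frac{N-n}{\ell}\Big\}\Big\},\qquad f^i_n=(1-\eta)\,T_n\,\chi(g_i(n)).$$

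The polynomial $g_i$ has no roots, and $T_n=1$ for all but at most $2\eta N$ of the $N$ indices. Hence $(f^i,0)$ is $\eta$-admissible.

The first differences of $T$ are at most $1/\ell$ in magnitude and have absolute sum at most $2$. Its second differences have absolute sum at most $4/\ell$. By the product rule, the first and second differences of $\phi_n=T_nT_{n+u}$ have absolute sums at most $4$ and $12/\ell$. Summation by parts gives

$$\frac1p|\hat\phi(h/p)|\le\min\Big\{1,\frac1{|h|},\frac2{\eta h^2}\Big\},\qquad|h|\le p/2 .$$

These bounds sum to $O(\log(1/\eta))$. Expanding $\phi$ in characters modulo $p$ and applying (2) proves the lemma. ∎

*Theorem 2:* There is an absolute constant $C$ such that, for all integers $N\ge2$, $t\ge1$ and $1\le M\le N^t$,

$$\Lambda(N,M)\le C\,t\,\sqrt N\,\log\log(16M).$$

*Proof:* We may take $t$ minimal, so that $t=O(\log2M)$. If $t+2>\sqrt N$, the trivial bound $\Lambda\le N$ suffices. Otherwise set

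$$\eta=\frac{c_1}{\log^4(2M)},\qquad K=C_1t\log(1/\eta).$$

For a small enough absolute constant $c_1$, condition (1) holds. Moreover, $K=O(t\log\log16M)$.

Round the sequences of Lemma 1 one at a time using Theorem 1. At each step, let the $y^j$ be the current versions of the other $M-1$ sequences. Each autocorrelation changes once, by at most $\sqrt N/2$, so the hypothesis on the $y^j$ always holds. Each cross-correlation changes twice. All final correlations are therefore at most $(K+1)\sqrt N$ in magnitude. ∎

By Proposition 1, the lasso with these codewords recovers any set of up to $c'\sqrt N/(t\log\log16M)$ sufficiently strong paths, where $c'>0$ is absolute. This holds for every maximum delay and for arbitrary activity patterns and channel signs.

### B. One User: Sidelobes Below the Square Root

For a single user, the covariance in Theorem 1 lets us start with a total autocorrelation that is exactly zero.

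*Lemma 2:* For every $\delta>0$ and all sufficiently large $L$, there is $g\in[-1,1]^L$ with

$$\|g\|_2^2\ge(1-\delta)L,\qquad\|\hat g\|_\infty^2\le(1+\delta)L .$$

The proof is given in Appendix B.

*Theorem 3:* For every $\varepsilon>0$ and all sufficiently large $N$, there is $x\in\{\pm1\}^N$ with $|C_x(u)|\le\varepsilon\sqrt N$ for all $u\ne0$. That is, $\Lambda(N,1)=o(\sqrt N)$.

*Proof:* Fix $\eta\le1/400$ satisfying (1) for $K=M=1$, with $20\eta^{1/4}\le\varepsilon$. Apply Lemma 2 with $\delta=\eta^8/2$ and $L=|I_\eta|\ge(1-2\eta)N-1$.

The function $(1+\delta)L-|\hat g|^2$ is a nonnegative even trigonometric polynomial of degree less than $L$. By the Fejér–Riesz theorem, it equals $|\hat v|^2$ for some $v\in\mathbb R^L$. Translate $g$ and $v$ to $I_\eta$, and put

$$f=(1-\eta)g,\qquad\Gamma=(1-\eta)^2vv^{\mathrm T}.$$

Then $\operatorname{tr}\Gamma\le2\delta L\le\eta^8N$ and $D_\Gamma\le2N$. Also $\|f\|_2^2\ge(1-8\eta)N$ for large $N$. Thus $(f,\Gamma)$ is $\eta$-admissible. Since $|\hat f|^2+D_\Gamma$ is constant, $F(u)=0$ for every $u\ne0$. Theorem 1 completes the proof. ∎

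# V. DISCUSSION

Theorems 2 and 3 separate one user from two. The ratio $\Lambda(N,M)/\sqrt N$ tends to zero for $M=1$, and it stays between positive constants for each fixed $M\ge2$. Periodic and odd-periodic correlations are sums or differences of two aperiodic ones, so both theorems apply to them with a factor of two.

The results have several limitations. The rounding is probabilistic, so the codewords have no closed form, and the constants are not intended for practical lengths. Theorem 3 gives no useful rate of convergence. The true growth of $\Lambda(N,1)$ remains wide open, since the recently announced resolution of the Barker conjecture [22] gives only $\Lambda(N,1)\ge2$ for $N>13$. We also do not know whether the factor $\log\log16M$ is necessary.

Finally, our results concern coherence and the worst-case guarantees that follow from it. They do not improve the scaling obtained in [1] under random user activity. Worst-case recovery of many more than $\sqrt N$ paths requires properties other than coherence, such as restricted isometry; see [23] for recent explicit matrices without the shift structure.

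# VI. CONCLUSION

We showed that nearly binary sequences with correlations of order $\sqrt N$ can be made binary at a small cost in every aperiodic correlation. This gives binary sequences with peak sidelobe level $o(\sqrt N)$. It also gives asynchronous codebooks whose coherence matches the order of the Welch bound for a fixed number of users, and is within a doubly logarithmic factor of it for polynomially many users.

# APPENDIX A
## PROOF OF THEOREM 1

Throughout, $c$ in (1) is a sufficiently small absolute constant. We iterate the following lemma.

*Lemma 3:* Let $K$, $M$, $\eta$ and the $y^j$ be as in Theorem 1, and suppose that $\eta N\ge2$. Let $(x,\Gamma)$ be $\eta$-admissible, with $|F(u)|\le(K+\frac12)\sqrt N$ for $u\ne0$. Then there is an $(\eta/2)$-admissible pair for which each $F(u)$ with $u\neq0$, and each $C_{x,y^j}(u)$, has changed by at most $3\eta^{1/4}\sqrt N$.

We first average $\Gamma$ over shifts. We then run a constrained random walk in two phases: one to inject the covariance, and one to move the entries toward $\pm1$.

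### A. Averaging over Shifts

Let $s=\lfloor\eta N/2\rfloor\ge\eta N/4$, and define

$$\bar\Gamma_{n,n'}=\frac1s\sum_{a=1}^s\Gamma_{n-a,n'-a}.$$

This matrix is positive semidefinite, is supported on $I_{\eta/2}\times I_{\eta/2}$, and satisfies $C_{\bar\Gamma}=C_\Gamma$. Write $\Gamma=\sum_iv^i(v^i)^{\mathrm T}$. For every finitely supported real sequence $g$ on $\mathbb Z$, Parseval's identity gives

$$g^{\mathrm T}\bar\Gamma g=\frac1s\sum_i\sum_{a=1}^sC_{v^i,g}(a)^2\le\frac4{\eta N}\int_{\mathbb T}D_\Gamma\,|\hat g|^2 .$$

By (c), the $L^\infty$, $L^1$ and $L^2$ norms of $D_\Gamma$ are at most $3N$, $\eta^8N$ and $\sqrt3\eta^4N$, respectively. Therefore

$$\|\bar\Gamma\|\le\frac{12}\eta,\qquad\bar\Gamma_{n,n}\le4\eta^7,\qquad g^{\mathrm T}\bar\Gamma g\le7\eta^3\,\big\||\hat g|^2\big\|_{L^2},\tag{3}$$

where $\|\cdot\|$ is the spectral norm.

### B. The Constrained Walk

Each phase monitors the functions $C_x(u)$ for $1\le u<N$ and $C_{x,y^j}(u)$ for $|u|<N$. These have *tolerance* $\eta^{1/4}\sqrt N$. The first phase also monitors each coordinate $x_n$, with tolerance $\eta/8$. There are at most $2MN$ monitored functions.

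The walk takes steps $x^{(r+1)}=x^{(r)}+\Delta_r$, with $r$ restarting from zero in each phase. For a monitored function $q$, put

$$\ell_q(r)=\sum_{r'<r}\langle\nabla q(x^{(r')}),\Delta_{r'}\rangle .$$

We call $q$ *frozen* once $|\ell_q|$ reaches its tolerance.

At step $r$, the phase supplies a matrix $W_r\succeq0$, determined by the past, with $\|W_r\|\le12/\eta$. Let $\Pi_r$ be the orthogonal projection onto the span of the vectors $W_r^{1/2}\nabla q(x^{(r)})$ for frozen $q$. Set

$$\Delta_r=\rho\,W_r^{1/2}(I-\Pi_r)\xi_r,\qquad W_r'=W_r^{1/2}\Pi_rW_r^{1/2}.$$

Here the $\xi_r$ are independent and uniform on $\{\pm1\}^N$, and $\rho>0$ is small, with $\rho^{-2}$ an integer. Then $0\preceq W_r'\preceq W_r$, and the conditional covariance of $\Delta_r$ is $\rho^2(W_r-W_r')$. Also, $\ell_q$ stops changing once $q$ is frozen.

The processes

$$z_u(r)=\sum_{r'<r}\Big(C_{\Delta_{r'}}(u)-\rho^2C_{W_{r'}-W'_{r'}}(u)\Big)$$

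are martingales. Expanding the quadratic function $C_x(u)$ gives the identity

$$C_{x^{(r)}}(u)=C_{x^{(0)}}(u)+\ell_u(r)+z_u(r)+\rho^2\sum_{r'<r}C_{W_{r'}-W'_{r'}}(u),\tag{4}$$

where $\ell_u$ denotes $\ell_q$ for $q(x)=C_x(u)$. The other monitored functions are linear, so each changes by exactly $\ell_q$.

We *abort* a phase as soon as more than $\eta^{10}N$ functions are frozen, or some $|z_u|$ exceeds $\eta/8$. Every step that is actually taken therefore satisfies

$$\operatorname{tr}W_r'\le\eta^{10}N\,\|W_r\|.\tag{5}$$

Each phase will keep $\|x\|_\infty\le1$ and take at most $200\rho^{-2}$ steps. Choose $\rho$ so small that one step changes every coordinate and every $\ell_q$ by at most $\eta/8$.

The increments of $z_u$ are at most $24\rho^2N/\eta$ in magnitude, so its final variance tends to zero with $\rho$. By Kolmogorov's maximal inequality for martingales and a union bound, we may assume that the $z_u$ cause an abort with probability at most $1/10$. Before an abort, every monitored correlation satisfies

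$$|\ell_q|+\max_u|z_u|\le\eta^{1/4}\sqrt N+\eta/4\le\tfrac32\eta^{1/4}\sqrt N.\tag{6}$$

It remains to bound the number of frozen functions. Put

$$V_q=\rho^2\sum_r\nabla q(x^{(r)})^{\mathrm T}\,W_r\,\nabla q(x^{(r)}),$$

where the sum is over the steps taken. We will verify that, on every path of the walk,

$$V_q\le800\eta N\ \text{ for correlations},\qquad V_q\le4\eta^7\ \text{ for monitored coordinates}.\tag{7}$$

Conditionally on the past, $\mathbb E\exp\langle g,\Delta_r\rangle\le\exp(\rho^2g^{\mathrm T}W_rg/2)$ for every $g$. Hence a bound $V_q\le V$ implies $\Pr(\max_r|\ell_q(r)|\ge a)\le2e^{-a^2/(2V)}$, by the exponential supermartingale inequality.

Under (7), each function is therefore frozen with probability at most $2\exp(-\eta^{-1/2}/1600)$. By Markov's inequality and (1), freezing causes an abort with probability at most

$$4M\eta^{-10}\exp\big(-\eta^{-1/2}/1600\big)\le\tfrac1{10}.$$

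### C. First Phase: Injecting the Covariance

Take $W_r=\bar\Gamma$ for $\rho^{-2}$ steps. Pair $x^{(r)}$ with the matrix

$$\Gamma_r=(1-r\rho^2)\bar\Gamma+\rho^2\sum_{r'<r}W'_{r'},$$

which satisfies $0\preceq\Gamma_r\preceq\bar\Gamma$. By (4), the total autocorrelation of this pair is $F(u)+\ell_u(r)+z_u(r)$. Before an abort, (6) shows that it is at most $2K\sqrt N$ in magnitude for $u\ne0$. Each coordinate moves by at most $\eta/4$ in total, so $\|x^{(r)}\|_\infty\le1-3\eta/4$.

We now verify (7). The trigonometric polynomial $|\hat x^{(r)}|^2+D_{\Gamma_r}$ has constant coefficient at most $2N$, and its other coefficients are the total autocorrelations. Since $D_{\Gamma_r}\ge0$, Parseval's identity gives

$$\big\||\hat x^{(r)}|^2\big\|_{L^2}\le(4N^2+8K^2N^2)^{1/2}\le4KN .$$

The same bound holds for each $y^j$.

The gradient of $C_x(u)$ is the restriction of the sequence $g_n=x_{n+u}+x_{n-u}$ to $0\le n<N$. The gradient of $C_{x,y^j}(u)$ is the restriction of a shift $g$ of $y^j$. In both cases $\||\hat g|^2\|_{L^2}\le16KN$, and the restriction does not affect $g^{\mathrm T}\bar\Gamma g$. Thus (3) gives $V_q\le112K\eta^3N\le800\eta N$. The bound for coordinates is also in (3).

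The phase therefore finishes without aborting with probability at least $4/5$. Fix such an outcome, and call the resulting pair $(x^*,\Gamma^*)$. By (3) and (5),

$$\operatorname{tr}\Gamma^*\le12\eta^9N,\qquad D_{\Gamma^*}\le D_\Gamma,\qquad N-\|x^*\|_2^2\le9\eta N.\tag{8}$$

### D. Second Phase: Moving Toward a Vertex

Start from $x^*$, with no function frozen. Put

$$A_r=\{n\in I_{\eta/2}:|x^{(r)}_n|<1-3\eta/4\},$$

and let $W_r$ be the diagonal projection onto the coordinates in $A_r$. The phase finishes when $|A_r|\le\eta N$. In addition to the earlier rules, we abort if

$$U_r=\rho^2\sum_{r'<r}|A_{r'}|$$

reaches $199\eta N$.

Taking $\rho^2\le\eta$, we always have $U_r\le200\eta N$. Hence there are at most $200\rho^{-2}$ steps. Only coordinates in $A_r$ move, so $\|x^{(r)}\|_\infty\le1-\eta/2$. All entries of the gradients are at most $2$ in magnitude, which gives $V_q\le800\eta N$ and proves (7).

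By (5), step $r$ increases $\|x\|_2^2$ in conditional expectation by

$$\rho^2(|A_r|-\operatorname{tr}W'_r)\ge\rho^2|A_r|/2 .$$

The total increase is at most $9\eta N$ by (8). The final value of $U_r$ thus has expectation at most $18\eta N$, and the new rule causes an abort with probability less than $1/10$. Hence the phase finishes without aborting with probability at least $7/10$.

Fix such an outcome, with final vector $x'$, and put

$$\Gamma'=\Gamma^*+\rho^2\sum_rW'_r .$$

Each $W_r$ is diagonal, so $C_{W_r}(u)=0$ for $u\ne0$. By (4), the total autocorrelation again changes by exactly $\ell_u+z_u$. Applying (6) to both phases gives the bound $3\eta^{1/4}\sqrt N$ of Lemma 3.

Finally, we check that $(x',\Gamma')$ is $(\eta/2)$-admissible. At most $\eta N$ indices remain in $A_r$, and at most $\eta N+1$ lie outside $I_{\eta/2}$. Every other index has $1-(x'_n)^2\le3\eta/2$. Hence

$$N-\|x'\|_2^2\le\tfrac72\eta N+1\le4\eta N,$$

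which gives (a). Every $W_r$ in either phase is supported on $I_{\eta/2}\times I_{\eta/2}$, which gives (b). For (c), use (5), (8) and $D_{W'_r}\le D_{W_r}=|A_r|$ to obtain

$$\operatorname{tr}\Gamma'\le12\eta^9N+200\eta^{10}N\le(\eta/2)^8N,\qquad D_{\Gamma'}\le D_\Gamma+200\eta N\le(3-200\eta)N .$$

This proves Lemma 3. ∎

### E. Proof of Theorem 1

Apply Lemma 3 with parameters $\eta,\eta/2,\eta/4,\dots$ until we hold an $\eta'$-admissible pair with $\eta'N<2$. The accumulated changes are at most

$$3\eta^{1/4}\sqrt N\sum_{i\ge0}2^{-i/4}\le19\eta^{1/4}\sqrt N\le\tfrac12\sqrt N,$$

so the hypothesis of the lemma holds at every stage.

Now discard the remaining covariance, and round each entry to a nearest point of $\{\pm1\}$. The vector moves by at most $8\eta'N$ in $\ell_1$ norm, and the covariance has trace at most $\eta'N$. Each total autocorrelation and each cross-correlation therefore changes by at most

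$$17\eta'N\le17\sqrt{2\eta'N}\le\eta^{1/4}\sqrt N .$$

This completes the proof. ∎

# APPENDIX B
## PROOF OF LEMMA 2

We sample a nearly binary function on a torus along quadratic paths. Each harmonic becomes a sum of chirps, and we arrange for these chirps to have nearly equal spectral heights and disjoint frequency bands. This outline and the recursion in Part A follow our recollection of [19]. Here the equalization and packing use Gauss sums and the Chinese remainder theorem.

Fix a small $\delta>0$. All choices in Parts A–C are independent of $L$.

### A. A Nearly Binary Trigonometric Polynomial

Set $G_0=0$ and

$$G_j(z_1,\dots,z_j)=G_{j-1}+\tfrac12(1-G_{j-1}^2)\cos2\pi z_j .$$

Then $|G_j|\le1$ by induction. The energies $E_j=\int G_j^2$ satisfy $E_j\ge E_{j-1}+(1-E_{j-1})^2/8$, so $E_j\to1$. Fix $m\ge2$ with $E_m\ge1-\delta$, and write

$$G(z)=G_m(z)=\sum_{a\in\mathcal A\cup-\mathcal A}c_a\,e(\langle a,z\rangle),\qquad\lambda_a=|c_a|^2>0 .$$

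Here $\mathcal A\subset\mathbb Z^m$ contains one frequency from each pair $\pm a$. Note that $\sum_{a\in\mathcal A}\lambda_a\le1/2$.

Every frequency is nonzero, and its last nonzero coordinate is $\pm1$. Distinct members of $\mathcal A$ are therefore not parallel. For each $a\in\mathcal A$, choose $u_a\in\mathbb Z^m$ with

$$\langle a,u_a\rangle=0,\qquad\langle b,u_a\rangle\ne0\quad\text{for }b\in\mathcal A\setminus\{a\}.$$

Also choose $v\in\mathbb R^m$ with $\langle a,v\rangle\ne0$ for all $a\in\mathcal A$.

### B. Separating the Harmonics

Choose disjoint open intervals $O_a\subset(0,\frac12)$ of lengths $\lambda_a$, for $a\in\mathcal A$. For $R>0$, put

$$J_a=\{s\in\mathbb T:R\sin2\pi s\in O_a+\mathbb Z\},\qquad J_{-a}=-J_a .$$

These open sets are pairwise disjoint and omit $0$. Define

$$\Phi=\{\varphi\in\mathbb T^m:\langle a,\varphi\rangle\in J_a\text{ for all }a\in\mathcal A\},\qquad P=\prod_{a\in\mathcal A}\lambda_a .$$

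For uniform $\varphi$, let $r_a(s)$ be the conditional probability, given $\langle a,\varphi\rangle=s$, that $\langle b,\varphi\rangle\in J_b$ for all $b\in\mathcal A\setminus\{a\}$. We claim that

$$r_a\to P/\lambda_a\quad\text{in }L^1(\mathbb T)\text{ as }R\to\infty.\tag{9}$$

For a nonzero integer vector $(k_b)_{b\in\mathcal A\setminus\{a\}}$, consider the trigonometric polynomial

$$p(\sigma)=\sum_bk_b\sin2\pi\langle b,\varphi+\sigma u_a\rangle,\qquad\sigma\in\mathbb T .$$

The derivative $p'(0)$ is a nonzero trigonometric polynomial in $\varphi$. Hence, for almost every $\varphi$, all these $p$ are nonconstant, and so $\int e(Rp(\sigma))\,d\sigma\to0$.

By Weyl's criterion, for almost every $\varphi$, the proportion of the orbit $\{\varphi+\sigma u_a\}$ that satisfies the conditions for all $b\ne a$ tends to $P/\lambda_a$. By bounded convergence, this also holds in $L^1(\mathbb T^m)$. Translation along the orbit preserves $\langle a,\varphi\rangle$, so taking conditional expectations proves (9).

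Similarly, $|J_a|\to\lambda_a$, and thus $|\Phi|=\int_{J_a}r_a\to P$. Remove from $\Phi$ the points at which $r_a(\langle a,\varphi\rangle)>(1+\delta)P/\lambda_a$ for some $a$. By (9), we can fix $R$ so that the remaining measure exceeds $P(1+\delta)/(1+2\delta)$.

Next put $\ell_a=\kappa|\langle a,v\rangle|$. Remove the points at which, for some $a$, the closed arc of length $\ell_a$ centered at $\langle a,\varphi\rangle$ is not contained in $J_a$. Since the $J_a$ are open, we can fix $\kappa>0$ so small that every $\ell_a<1$ and the same lower bound on the measure holds.

Let $\nu$ be the uniform distribution on the remaining set. Under $\nu$, each $\langle a,\varphi\rangle$ has density at most $(1+2\delta)/\lambda_a$.

### C. Packing the Frequency Bands

Sample $\varphi_1,\dots,\varphi_H$ independently from $\nu$, and represent them in $[0,1)^m$. Let $Y_{a,h}\subset(0,1)$ be the closed interval of length $\ell_a$ centered at the fractional part of $\langle a,\varphi_h\rangle$.

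By the Glivenko–Cantelli theorem, for all large $H$ there is an outcome in which, for each $a$, no point lies in more than $(1+3\delta)H\ell_a/\lambda_a$ of these intervals. By the prime number theorem, for large $H$ there are distinct odd primes $q_a$, $a\in\mathcal A$, exceeding every $|\langle b,u_{b'}\rangle|$, such that

$$(1+3\delta)\frac{H\ell_a}{\lambda_a}\le q_a\le(1+4\delta)\frac{H\ell_a}{\lambda_a}.\tag{10}$$

Fix these choices. Put $Q=\prod_{a\in\mathcal A}q_a$, $q_{-a}=q_a$ and $Q_a=Q/q_a$.

For each $a\in\mathcal A$, color the intervals $Y_{a,h}$ greedily in order of their left endpoints. This gives colors $k_{a,h}\in\mathbb Z/q_a\mathbb Z$ such that intersecting intervals have different colors. Each $a$ has a coordinate equal to $\pm1$, so the Chinese remainder theorem gives vectors $w_h\in\mathbb Z^m$ with

$$\lfloor\langle a,\varphi_h\rangle\rfloor+\langle a,w_h\rangle\equiv k_{a,h}\pmod{q_a}\qquad\text{for all }a\in\mathcal A .$$

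Set $\theta_h=(\varphi_h+w_h)/Q$. We claim that the arcs

$$\langle a,\theta_h\rangle+\frac j{Q_a}+\Big[-\frac{\ell_a}{2Q},\frac{\ell_a}{2Q}\Big]\subset\mathbb T,\tag{11}$$

for $a\in\mathcal A\cup-\mathcal A$, $1\le h\le H$ and $0\le j<Q_a$, are pairwise disjoint.

To see this, multiply by $Q$ and work in $\mathbb R/Q\mathbb Z$. Arcs with different $a$ reduce modulo $1$ into different sets $J_a$. For fixed $a\in\mathcal A$, reduction modulo $q_a$ gives the arcs $k_{a,h}+Y_{a,h}$, which are disjoint for different $h$. The case of $-a$ follows by reflection. For fixed $a$ and $h$, different values of $j$ give translates by distinct multiples of $q_a$, and $\ell_a<1$.

### D. The Sequence and Its Spectrum

Fix a smooth function $\psi:\mathbb R\to[0,1]$ with compact support in $(-\frac12,\frac12)$ and $\int\psi^2\ge1-\delta$. Put $B=L/H$ and $n_h=(h-\frac12)B$. Define

$$g_n=\sum_{h=1}^H\psi\Big(\frac{n-n_h}B\Big)\,G\Big(n\theta_h+\frac{\kappa(n-n_h)^2}{2QB}\,v+n^2\sum_{b\in\mathcal A}\frac{u_b}{q_b}\Big).$$

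The cutoffs have disjoint supports inside $(0,L)$, so $g\in[-1,1]^L$.

For each frequency $a$, the fraction $\sum_b\langle a,u_b\rangle/q_b$ has the odd number $Q_a$ as its reduced denominator. The evaluation of quadratic Gauss sums therefore gives

$$e\Big(n^2\sum_b\frac{\langle a,u_b\rangle}{q_b}\Big)=\sum_{j=0}^{Q_a-1}\gamma_{a,j}\,e(jn/Q_a),\qquad|\gamma_{a,j}|=Q_a^{-1/2}.$$

Thus $\hat g(\omega)=\sum_{a,h,j}c_a\gamma_{a,j}S_{a,h,j}(\omega)$, where

$$S_{a,h,j}(\omega)=\sum_n\psi\Big(\frac{n-n_h}B\Big)\,e\Big(\beta n+\frac{\alpha(n-n_h)^2}{2B}\Big),$$

with $\alpha=\kappa\langle a,v\rangle/Q$ and $\beta=\omega+\langle a,\theta_h\rangle+j/Q_a$. Note that $|\alpha|=\ell_a/Q\in(0,1)$.

Let $k$ be an integer nearest to $\beta$. As $L\to\infty$, uniformly in $\omega$,

$$|S_{a,h,j}(\omega)|=\sqrt{B/|\alpha|}\;\psi\big((k-\beta)/\alpha\big)+O(1).\tag{12}$$

Indeed, Poisson summation writes $S_{a,h,j}$ as a sum over $k'\in\mathbb Z$ of unimodular multiples of

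$$B\int\psi(y)\,e\big(B((\beta-k')y+\alpha y^2/2)\big)\,dy .$$

For $k'\ne k$, two integrations by parts bound this by $O(B^{-1}|\beta-k'|^{-2})$. For $k'=k$, put $y_0=(k-\beta)/\alpha$ and write $\psi(y)=\int\Psi(\xi)e(\xi y)\,d\xi$. The Fresnel integral formula shows that this term has magnitude

$$\sqrt{B/|\alpha|}\;\Big|\int\Psi(\xi)\,e(\xi y_0)\,e\Big(-\frac{\xi^2}{2B\alpha}\Big)d\xi\Big|=\sqrt{B/|\alpha|}\,\big(\psi(y_0)+O(1/B)\big).$$

This proves (12).

The main term in (12) vanishes unless $-\omega$ lies in the corresponding arc (11). At most one main term is therefore nonzero at each $\omega$. The number of terms does not depend on $L$, so (10) gives

$$\|\hat g\|_\infty\le\max_a\sqrt{\frac{\lambda_aq_aL}{H\ell_a}}+O(1)\le\sqrt{(1+4\delta)L}+O(1).$$

Integrating the squares of the disjointly supported main terms gives

$$\|g\|_2^2=\int_{\mathbb T}|\hat g|^2=\sum_{a,h,j}\frac{\lambda_a}{Q_a}\,B\int\psi^2+O(\sqrt L)=L\,E_m\int\psi^2+O(\sqrt L).$$

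This is at least $(1-\delta)^2L-O(\sqrt L)$. Starting with $\delta/5$ in place of $\delta$ proves the lemma. ∎

# REFERENCES

[1] L. Applebaum, W. U. Bajwa, M. F. Duarte, and R. Calderbank, "Asynchronous code-division random access using convex optimization," arXiv:1101.1477, 2011.

[2] Y. Chi, Y. Xie, and R. Calderbank, "Compressive demodulation of mutually interfering signals," arXiv:1303.3904, 2013.

[3] L. R. Welch, "Lower bounds on the maximum cross correlation of signals," *IEEE Trans. Inform. Theory*, vol. 20, 1974.

[4] V. I. Levenshtein, "New lower bounds on aperiodic crosscorrelation of binary codes," *IEEE Trans. Inform. Theory*, vol. 45, 1999.

[5] J. W. Moon and L. Moser, "On the correlation function of random binary sequences," *SIAM J. Appl. Math.*, vol. 16, 1968.

[6] N. Alon, S. Litsyn, and A. Shpunt, "Typical peak sidelobe level of binary sequences," *IEEE Trans. Inform. Theory*, vol. 56, 2010.

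[7] K.-U. Schmidt, "The peak sidelobe level of random binary sequences," *Bull. London Math. Soc.*, vol. 46, 2014.

[8] K.-U. Schmidt, "Binary sequences with small peak sidelobe level," *IEEE Trans. Inform. Theory*, vol. 58, 2012.

[9] D. V. Sarwate, "An upper bound on the aperiodic autocorrelation function for a maximal-length sequence," *IEEE Trans. Inform. Theory*, vol. 30, 1984.

[10] J. Jedwab and K. Yoshida, "The peak sidelobe level of families of binary sequences," *IEEE Trans. Inform. Theory*, vol. 52, 2006.

[11] K.-U. Schmidt, "Sequences with small correlation," *Des. Codes Cryptogr.*, vol. 78, 2016.

[12] L. Ein-Dor, I. Kanter, and W. Kinzel, "Low autocorrelated multiphase sequences," *Phys. Rev. E*, vol. 65, 2002.

[13] J. Spencer, "Six standard deviations suffice," *Trans. Amer. Math. Soc.*, vol. 289, 1985.

[14] N. Bansal, "Constructive algorithms for discrepancy minimization," in *Proc. IEEE FOCS*, 2010.

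[15] S. Lovett and R. Meka, "Constructive discrepancy minimization by walking on the edges," *SIAM J. Comput.*, vol. 44, 2015.

[16] R. Eldan, "Thin shell implies spectral gap up to polylog via a stochastic localization scheme," *Geom. Funct. Anal.*, vol. 23, 2013.

[17] J.-P. Kahane, "Sur les polynômes à coefficients unimodulaires," *Bull. London Math. Soc.*, vol. 12, 1980.

[18] P. Balister, B. Bollobás, R. Morris, J. Sahasrabudhe, and M. Tiba, "Flat Littlewood polynomials exist," *Ann. of Math.*, vol. 192, 2020.

[19] OpenAI, preprint on asymptotically minimal maxima of real Littlewood polynomials, 2026. Cited from memory; bibliographic details unverified.

[20] J. A. Tropp, "Just relax: Convex programming methods for identifying sparse signals in noise," *IEEE Trans. Inform. Theory*, vol. 52, 2006.

[21] W. M. Schmidt, *Equations over Finite Fields: An Elementary Approach*. Springer, 1976.

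[22] OpenAI, "The circulant Hadamard conjecture," preprint, github.com/openai/math, Sep. 2026.

[23] C. Kümmerle and D. G. Mixon, "Explicit restricted isometries with $k=m^{2/3-o(1)}$," arXiv:2611.14475, 2026.
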